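\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\Spin}{\mathsf{Spin}}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Sq}{Sq}

\title{Planarity and dimension bounds for Anosov subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

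\begin{document}
\frenchspacing

\begin{abstract}
We prove that, for $k$ odd, the Gromov boundary of a $k$-Anosov subgroup of $\Sp_{2m}(\C)$ or $\SL_{2k}(\C)$ embeds in the $2$-sphere. Hence Borel Anosov subgroups of $\SL_{4q+2}(\C)$ and $\Sp_{2m}(\C)$ have virtual cohomological dimension at most $3$, and the cubulated groups which virtually arise in this way are exactly the virtually convex cocompact Kleinian groups.

We also prove planarity for relatively Anosov groups with connected boundary and for some real Grassmannians. Finally, we find the largest mod $2$ cohomological dimension of a $k$-Anosov subgroup of $\SL_{2k}(\R)$ for every $k$ not divisible by $16$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the complex counterpart of a question of Sambarino. Anosov subgroups, defined by Labourie \cite{Lab} and Guichard--Wienhard \cite{GW}, are hyperbolic groups whose boundaries embed in a flag manifold as sets of pairwise transverse flags. Sambarino asked whether every Borel Anosov subgroup of $\SL_d(\R)$ is virtually free or virtually a surface group, that is, virtually isomorphic to a convex cocompact subgroup of $\SL_2(\R)$. The answer is positive for $d=3,4$ \cite{CT}, for $d\equiv2 \bmod 4$ \cite{Tso}, and for $d\equiv 3,4,5\bmod 8$ \cite{Dey}. It is also positive for $k$-Anosov subgroups of $\Sp_{2m}(\R)$ with $k$ odd \cite{DGR,PT}. Tsouvalas--Zhu \cite{TZ} extended several of these results to relatively Anosov groups. See also \cite{Can,ER,Li}.

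Over $\C$ the basic examples are the convex cocompact Kleinian groups. The principal homomorphism from $\SL_2(\C)$ makes them Borel Anosov in every complex simple Lie group, and one can ask whether other groups occur. They do in $\SL_3(\C)$, which contains $\mathsf{SU}(2,1)$. For $\Sp_{2m}(\C)$, Pozzetti--Tsouvalas \cite{PT} showed that the boundary of a $1$-Anosov subgroup cannot properly contain a $2$-sphere. Farre--Pozzetti--Viaggi \cite{FPV} obtained Kleinian groups under an additional hyperconvexity hypothesis.

Excluding spheres says nothing about the many boundaries which contain no disc, such as the Menger curve. As far as we know, it was open whether these can occur, and the available bounds on cohomological dimension grew linearly with the size of the matrices \cite{CT}. Our main result shows that the boundary is always planar.

\begin{theorem}\label{thm:complex}
Let $k$ be odd, and let $\Gamma$ be a $k$-Anosov subgroup of $\SL_{2k}(\C)$, or of $\Sp_{2m}(\C)$ with $m\geq k$. Then $\partial_\infty\Gamma$ embeds in $S^2$. In particular $\vcd(\Gamma)\leq3$, with equality only if $\partial_\infty\Gamma\cong S^2$.
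\end{theorem}

The bound is attained, and the conclusion fails for every even $k$ (Remark~\ref{rem:sharp}). Call a group \emph{cubulated} if it acts geometrically on a CAT(0) cube complex. Every cubulated hyperbolic group admits a $1$-Anosov representation in some dimension \cite{DFWZ}. Combining our theorem with results of Ha\"issinsky \cite{Hai} and Markovic \cite{Mar}, we determine which of them are virtually Borel Anosov in the following groups.

\begin{corollary}\label{cor:Borel}
Let $\mathsf G$ be $\SL_{4q+2}(\C)$, $\Sp_{2m}(\C)$, $\Spin_n(\C)$ with $n\geq5$ and $n\equiv3,4,5\bmod 8$, or the simply connected complex group of type $E_7$.
\begin{enumerate}
\item The boundary of any Borel Anosov subgroup of $\mathsf G$ embeds in $S^2$.
\item A cubulated hyperbolic group is virtually isomorphic to a Borel Anosov subgroup of $\mathsf G$ if and only if it is virtually isomorphic to a convex cocompact Kleinian group.
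\end{enumerate}
\end{corollary}

We do not remove the cubulation hypothesis in (2). By (1), it can be dropped if every hyperbolic group with planar boundary is virtually Kleinian. That statement contains Cannon's conjecture, and we do not address it here.

There are also a relative version and a real version of Theorem~\ref{thm:complex}.

\begin{theorem}\label{thm:relative}
Let $k$ be odd, and suppose that $(\Gamma,\mathcal P)$ admits a relatively $k$-Anosov representation into $\SL_{2k}(\C)$ or $\Sp_{2m}(\C)$. If the Bowditch boundary $\partial(\Gamma,\mathcal P)$ is connected, then it embeds in $S^2$.
\end{theorem}

\begin{theorem}\label{thm:real}
Let $\Gamma$ be a $k$-Anosov subgroup of $\SL_d(\R)$. Suppose that $d=2k$ and $k\equiv2\bmod4$, or that $d=2k+1$ and $k\equiv1,2\bmod 4$. Then $\partial_\infty\Gamma$ embeds in $S^2$.
\end{theorem}

For one-ended groups with $d=2k+1$ and $k$ odd, an embedding into $S^k$ was constructed in \cite[Thm.~5.5]{TZ}.

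In the remaining real cases the method bounds the dimension of the boundary. For $1\leq k\leq d/2$, put
\[
h(d,k):=\min\Big\{j>d-2k:\ \binom{d-k}{j}\text{ is odd}\Big\}.
\]
By Lucas' theorem, $h(2k,k)$ is the largest power of $2$ dividing $k$. We write $\vcd_{\F_2}$ for virtual cohomological dimension over $\F_2$.

\begin{theorem}\label{thm:dimension}
If $\Gamma$ is a $k$-Anosov subgroup of $\SL_d(\R)$ and $k\leq d/2$, then $\vcd_{\F_2}(\Gamma)\leq h(d,k)+1$. This bound is attained whenever $d=2k$ and $16\nmid k$.
\end{theorem}

Thus for $k=2^a(2b+1)$ and $a=0,1,2,3$, the largest value of $\vcd_{\F_2}$ on $k$-Anosov subgroups of $\SL_{2k}(\R)$ is $2,3,5,9$ respectively. By comparison, Canary--Tsouvalas \cite[Thm.~1.3]{CT} proved that $\vcd(\Gamma)\leq d-k$, unless $(d,k)$ is $(2,1)$, $(4,2)$, $(8,4)$ or $(16,8)$. We can also improve their integral bound for most pairs $(d,k)$.

\begin{corollary}\label{cor:integral}
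Let $3\leq k\leq d/2$, and let $2^s$ be the least power of $2$ with $2^s\geq k$. If $d-k\not\equiv0,1\bmod 2^s$, then every $k$-Anosov subgroup $\Gamma$ of $\SL_d(\R)$ has $\vcd(\Gamma)\leq d-k-1$.
\end{corollary}

Our starting point is the argument of \cite[Lem.~5.4 and Thm.~5.5]{TZ}, which has antecedents in \cite{Tso,PT}. After one limit point is removed, the other limit planes can be lifted to vectors in an exterior power. Transversality then produces a nowhere vanishing function of pairs, which changes sign when the two points are exchanged. In \cite{TZ} this function is real, and it is played against connectedness of a space of pairs. We allow complex or matrix values, and obtain the vanishing of a power of the Stiefel--Whitney class of the exchange.

The other ingredients are classical. Determinants and Kuratowski graphs were used to prove planarity in the theory of complex Haar systems \cite{SY,HU}. The binomial coefficients come from Hopf's argument for nonsingular bilinear maps \cite{Hopf}; see \cite{FRS} for the linear problem corresponding to full flags, and \cite{ER} for transverse spheres.

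\section{Preliminaries}

\subsection{Transverse sets}
Let $\mathbb K=\R$ or $\C$ and $k\leq d/2$. A set $\Lambda$ of flags $x=(x^k\subset x^{d-k})$ in $\mathbb K^d$ is \emph{transverse} if $x^k\oplus y^{d-k}=\mathbb K^d$ for all distinct $x,y\in\Lambda$.

We use only one property of the Anosov condition. The limit map of a $k$-Anosov subgroup $\Gamma<\SL_d(\mathbb K)$ is a homeomorphism from $\partial_\infty\Gamma$ onto a transverse set \cite{GW}. The same holds for the Bowditch boundary in the relative case; see \cite[\S2]{TZ}. If $\Gamma<\Sp_{2m}(\C)$, then $x^{2m-k}$ is the symplectic orthogonal of $x^k$.

Let $(V,\omega)$ be a complex symplectic vector space. We call $\Lambda\subset\proj(V)$ \emph{$\omega$-transverse} if $\omega$ is non-zero on every pair of distinct lines of $\Lambda$.

\begin{lemma}\label{lem:reduction}
In Theorems~\ref{thm:complex} and~\ref{thm:relative} and in Corollary~\ref{cor:Borel}(1), the boundary is homeomorphic to an $\omega$-transverse set.
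\end{lemma}

\begin{proof}
In the two theorems, use the Pl\"ucker embedding $x\mapsto\wedge^kx^k$. For $\SL_{2k}(\C)$, give $\wedge^k\C^{2k}$ the form $(u,v)\mapsto u\wedge v$. For $\Sp_{2m}(\C)$, give $\wedge^k\C^{2m}$ the $k$-th exterior power of the symplectic form. Both forms are non-degenerate, and both are antisymmetric because $k$ is odd. They are non-zero on a pair of Pl\"ucker lines exactly when the corresponding flags are transverse.

Each group in Corollary~\ref{cor:Borel} has a symplectic fundamental representation. These are, in order, $\wedge^{2q+1}\C^{4q+2}$, $\C^{2m}$, a spin or half-spin representation, and the representation of dimension $56$. The image of a Borel Anosov subgroup under such a representation is $1$-Anosov \cite[\S4]{GW}.
\end{proof}

\subsection{Boundaries of hyperbolic groups}
Anosov subgroups are finitely generated and linear, hence virtually torsion-free. We will use the following standard facts about a virtually torsion-free hyperbolic group $\Gamma$. Recall that a \emph{Peano continuum} is a compact, connected, locally connected metric space.

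\begin{enumerate}
\item[(B1)] If $\Gamma$ is one-ended, then $\partial_\infty\Gamma$ is a Peano continuum without cut points \cite{BM,Swa}, on which $\Gamma$ acts minimally.
\item[(B2)] If $\partial_\infty\Gamma$ has an open subset homeomorphic to $\R^2$, then $\partial_\infty\Gamma\cong S^2$ \cite[Thm.~4.4]{KB}.
\item[(B3)] The components of $\partial_\infty\Gamma$ other than points are the translates of the boundaries of finitely many one-ended quasiconvex subgroups, the vertex groups of a Stallings--Dunwoody splitting. For each $\varepsilon>0$, only finitely many components have diameter greater than $\varepsilon$ \cite{GMRS}.
\item[(B4)] We have $\vcd(\Gamma)=\dim\partial_\infty\Gamma+1$. If $\vcd_{\F_2}(\Gamma)=m+1\geq2$, then $H^m(\partial_\infty\Gamma;\F_2)\neq0$ \cite{BM}.
\end{enumerate}

Throughout, cohomology is \v Cech cohomology, with coefficients in $\F_2$ unless stated otherwise.

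\subsection{Spaces of pairs}
For a metrizable space $Z$, let $Z^{(2)}$ be the space of ordered pairs of distinct points, and let $B(Z)$ be its quotient by the exchange $(x,y)\mapsto(y,x)$. This double cover defines a real line bundle $\lambda$ over $B(Z)$, and we put
\[
w_Z:=w_1(\lambda)\in H^1(B(Z)).
\]
If $Z'\subset Z$, then $w_Z$ restricts to $w_{Z'}$. A continuous map $F$ from $Z^{(2)}$ to a real vector space $E$ is \emph{odd} if $F(y,x)=-F(x,y)$. Odd maps are the same as sections of $E\otimes\lambda$.

We need three classical results on planarity.

\begin{theorem}[van Kampen \cite{vK}]\label{thm:vK}
If $Z$ is one of the Kuratowski graphs $K_5$ and $K_{3,3}$, then $w_Z^2\neq0$.
\end{theorem}

This is the non-vanishing of the mod $2$ van Kampen obstruction. We also have $w_{S^2}^2\neq0$, since the antipodal pairs form a copy of $\R\proj^2$ in $B(S^2)$ over which $\lambda$ is the tautological bundle.

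\begin{theorem}[Claytor \cite{Cl1,Cl2}]\label{thm:Claytor}
Let $X$ be a Peano continuum which does not embed in $S^2$. Then $X$ contains a one-dimensional Peano continuum which does not embed in $S^2$. If $X$ has no cut points, then it contains $K_5$ or $K_{3,3}$.
\end{theorem}

\begin{theorem}[Skopenkov \cite{Sko}]\label{thm:Skopenkov}
A Peano continuum $X$ which admits an odd map $X^{(2)}\to\C\smallsetminus\{0\}$ embeds in the plane.
\end{theorem}

\section{Odd maps on transverse sets}

We begin with the complex version of the function used in \cite{TZ}.

\begin{proposition}\label{prop:complex}
Let $\Lambda\subset\proj(V)$ be $\omega$-transverse, and let $Z\subset\Lambda$. Suppose that $Z\neq\Lambda$, or that $Z$ is compact of dimension at most one. Then there is an odd map $Z^{(2)}\to\C\smallsetminus\{0\}$, and $w_Z^2=0$.
\end{proposition}

\begin{proof}
We first find a continuous map $s\colon Z\to V\smallsetminus\{0\}$ with $s(x)\in x$. If $Z\neq\Lambda$, fix a non-zero vector $v$ in a line belonging to $\Lambda\smallsetminus Z$. By transversality, each $x\in Z$ contains a unique vector $s(x)$ with $\omega(s(x),v)=1$. If $Z$ is compact of dimension at most one, then $H^2(Z;\Z)=0$. The tautological complex line bundle is therefore trivial over $Z$, and we take any nowhere vanishing section.

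The map $(x,y)\mapsto\omega(s(x),s(y))$ is odd and nowhere zero. It defines a nowhere vanishing section of $\lambda\oplus\lambda$, so $w_Z^2=w_2(\lambda\oplus\lambda)=0$.
\end{proof}

For real flags we use a matrix in place of a determinant.

\begin{proposition}\label{prop:real}
Let $\Lambda$ be a transverse set of flags $(x^k\subset x^{d-k})$ in $\R^d$, and let $Z$ be a proper subset of $\Lambda$. Then there is a continuous injection $Z\to\R^{d-k}$, and $w_Z^{h(d,k)}=0$.
\end{proposition}

\begin{proof}
Fix $z\in\Lambda\smallsetminus Z$, put $F:=z^{d-k}$, and choose a complement $E$ of $F$. For $x\in Z$ the plane $x^k$ is transverse to $F$. It is therefore the graph of a linear map $A(x)\colon E\to F$, which depends continuously on $x$.

If $x\neq y$, then $x^k\cap y^k\subset x^k\cap y^{d-k}=0$, so $A(x)-A(y)$ is injective. In particular $x\mapsto A(x)e$ is injective for any non-zero $e\in E$.

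The map $(x,y)\mapsto A(x)-A(y)$ is odd. It thus defines an injective bundle map over $B(Z)$ from the trivial bundle $E$ to $F\otimes\lambda$. The quotient bundle has rank $d-2k$ and total Stiefel--Whitney class $(1+w_Z)^{d-k}$. Hence
\[
\binom{d-k}{j}w_Z^j=0\quad\text{for all } j>d-2k,
\]
and we take $j=h(d,k)$.
\end{proof}

\section{Proofs of the planarity theorems}

Theorems~\ref{thm:complex} and~\ref{thm:real} are both consequences of the following statement.

\begin{theorem}\label{thm:planar}
Let $\Gamma$ be a virtually torsion-free hyperbolic group. Suppose that $w_Z^2=0$ for every proper subset $Z\subset\partial_\infty\Gamma$. Then $\partial_\infty\Gamma$ embeds in $S^2$.
\end{theorem}

\subsection{Connected boundaries}

\begin{lemma}\label{lem:components}
Under the hypotheses of Theorem~\ref{thm:planar}, either $\partial_\infty\Gamma\cong S^2$, or every component of $\partial_\infty\Gamma$ is homeomorphic to a nowhere dense subset of the plane.
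\end{lemma}

\begin{proof}
Let $X$ be a component with more than one point. By (B3), $X$ is the boundary of a one-ended hyperbolic group $\Delta$. By (B1), it is a Peano continuum without cut points.

Suppose that $X$ does not embed in $S^2$. By Theorem~\ref{thm:Claytor}, it contains a Kuratowski graph $Z$. We have $Z\neq X$, since otherwise the vertices of $Z$ would form a finite $\Delta$-invariant subset of $X$. So $w_Z^2=0$ by hypothesis, which contradicts Theorem~\ref{thm:vK}.

We may therefore view $X$ as a subset of $S^2$. If it has an interior point, then $X\cong S^2$ by (B2). In that case $w_X^2\neq0$, and the hypothesis forces $X=\partial_\infty\Gamma$. Otherwise $X$ is nowhere dense in $S^2$, and it misses a point.
\end{proof}

\subsection{Disconnected boundaries}
The next lemma assembles the components in a single plane.

\begin{lemma}\label{lem:assemble}
Let $X$ be a compact metric space. Suppose that every component of $X$ is homeomorphic to a nowhere dense subset of the plane. Suppose also that, for each $\varepsilon>0$, only finitely many components have diameter greater than $\varepsilon$. Then $X$ embeds in the plane.
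\end{lemma}

\begin{proof}
We build a rooted tree of pairs $(Y,D)$, where $Y\subset X$ is non-empty and clopen and $D$ is a closed round disc. The root consists of $X$ and the unit disc.

Let $(Y,D)$ be a pair at depth $n$. Choose a component $K$ of $Y$ of largest diameter, and an embedding $f_K\colon K\to\operatorname{int}D$ with nowhere dense image.
\medskip

\noindent\emph{Claim. The set $Y\smallsetminus K$ is a finite or countable disjoint union of non-empty clopen sets $Y_j$ with $\diam Y_j\leq\diam K+2^{-n}$. If there are infinitely many, then $\diam Y_j\to0$ and $d(Y_j,K)\to0$.}
\medskip

Every component of a compact metric space has arbitrarily small clopen neighbourhoods. We proceed in steps $i=1,2,\dots$. At step $i$, let $R$ be the clopen subset of $Y$ which has not yet been covered. Cover the compact set $\{y\in R:d(y,K)\geq1/i\}$ by finitely many clopen subsets of $R\smallsetminus K$. Take each of them to be a neighbourhood of a component meeting this compact set, contained in the $2^{-n-i}$-neighbourhood of that component. Then make these sets disjoint.

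Components used at different steps are distinct, so their diameters tend to $0$. Everything covered after step $i$ lies within $1/i$ of $K$. This proves the claim.
\medskip

Let $x_j\in K$ be a point nearest to $Y_j$. Since $f_K(K)$ is closed and nowhere dense, we can successively choose disjoint closed discs $D_j\subset\operatorname{int}D\smallsetminus f_K(K)$ such that $D_j$ lies within $1/j$ of $f_K(x_j)$ and $\diam D_j\leq2^{-j}\diam D$. The pairs $(Y_j,D_j)$ are the children of $(Y,D)$.

Along an infinite branch of the tree the chosen components are distinct. By the claim, the diameters of the clopen sets along the branch tend to $0$, and so do those of the discs. Each $x\in X$ therefore either lies in a chosen component $K$, or is the only point common to the clopen sets of an infinite branch. In the first case put $f(x):=f_K(x)$. In the second, let $f(x)$ be the point common to the discs of the branch.

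We have $f(Y)\subset D$ for every pair $(Y,D)$. This shows that $f$ is injective, and that it is continuous at points of the second kind. Now let $x\in K$, and let $y_l\to x$ with $y_l\in Y_{j_l}$. Each $Y_j$ is closed and misses $K$, so $j_l\to\infty$, and hence $x_{j_l}\to x$. Since $f(y_l)\in D_{j_l}$, it follows that $f(y_l)\to f_K(x)$. Thus $f$ is continuous, and it is an embedding because $X$ is compact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
Combine Lemma~\ref{lem:components}, (B3) and Lemma~\ref{lem:assemble}.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
By Lemma~\ref{lem:reduction} and Proposition~\ref{prop:complex}, the hypothesis of Theorem~\ref{thm:planar} holds. So $\partial_\infty\Gamma$ embeds in $S^2$, and $\vcd(\Gamma)\leq3$ by (B4). If equality holds, then $\partial_\infty\Gamma$ is a two-dimensional subset of $S^2$. It then has an interior point, and (B2) applies.
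\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Borel}]
The proof just given also yields (1).

For (2), we use the theorem that a cubulated hyperbolic group whose boundary embeds in $S^2$ is virtually isomorphic to a convex cocompact Kleinian group. It is due to Ha\"issinsky \cite{Hai} and, when the boundary is the whole sphere, to Markovic \cite{Mar}; both rely on Agol \cite{Agol}. Together with (1) it gives one implication.

Conversely, a convex cocompact Kleinian group has a torsion-free, orientation-preserving subgroup of finite index. This subgroup lifts to $\SL_2(\C)$ \cite{Cul}, and its image under the principal homomorphism $\SL_2(\C)\to\mathsf G$ is Borel Anosov \cite{GW}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
If $d=2k$ and $k\equiv2\bmod4$, then $h(d,k)=2$. If $d=2k+1$ and $k\equiv1,2\bmod4$, then $\binom{k+1}{2}$ is odd, and again $h(d,k)=2$. Apply Proposition~\ref{prop:real} and Theorem~\ref{thm:planar}.
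\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relative}]
A connected Bowditch boundary is a Peano continuum \cite{DH}, although it may have cut points. Suppose that it does not embed in $S^2$. By Theorem~\ref{thm:Claytor}, it contains a non-planar one-dimensional Peano continuum $Z$. Lemma~\ref{lem:reduction} and Proposition~\ref{prop:complex} give an odd map $Z^{(2)}\to\C\smallsetminus\{0\}$. This contradicts Theorem~\ref{thm:Skopenkov}.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $\Gamma$ be a cocompact lattice in $\SL_2(\C)$. The sum of $k$ copies of $\C^2$ and a trivial representation makes $\Gamma$ a $k$-Anosov subgroup of $\Sp_{2m}(\C)$, for any $m\geq k$. For $m=k$ it lies in $\SL_{2k}(\C)$. So the bound $\vcd\leq3$ is attained.

Now let $\Gamma$ be a cocompact lattice in $\Sp(1,1)<\Sp_4(\C)$. It is $2$-Anosov and has boundary $S^3$. Taking $k/2$ copies of $\C^4$ in the same way shows that Theorem~\ref{thm:complex} fails for every even $k$.
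\end{remark}

\section{Constraints on cohomological dimension}

To use the higher powers of $w_Z$, we need a form of the Borsuk--Ulam theorem for spaces which may contain no spheres. It is a consequence of Steenrod's description of the cohomology of a square.

\begin{lemma}\label{lem:BU}
Let $Z$ be a locally compact separable metric space, and let $m\geq1$. If $H^m_c(Z)\neq0$, then $w_Z^{m-1}\neq0$.
\end{lemma}

\begin{proof}
Let $Y$ be the one-point compactification of $Z$, based at infinity, so that $\widetilde H^*(Y)=H^*_c(Z)$. The group $C_2$ acts on $Y\wedge Y$ by exchanging the factors, and its fixed set is the diagonal copy of $Y$. Write $H^*(BC_2)=\F_2[w]$. Since the action is free off the diagonal, there is an exact sequence of $\F_2[w]$-modules
\[
\widetilde H^*_{C_2}(Y\wedge Y)\xrightarrow{\ r\ }\widetilde H^*(Y)\otimes\F_2[w]\xrightarrow{\ \delta\ }H_c^{*+1}(B(Z)).
\]
On the last term, $w$ acts by cup product with $w_Z$.

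The first term is spanned by transfers and by the classes $w^jP(a)$, where $P(a)$ is the external square of a homogeneous class $a\in\widetilde H^*(Y)$. The map $r$ kills the transfers, and for $a$ of degree $n$ we have
\[
r(P(a))=\sum_{i=0}^n w^{n-i}\Sq^i a.
\]
For finite complexes these facts are in \cite[Chs.~VII--VIII]{SE}. They pass to $Y$ by continuity of \v Cech cohomology, since $Y$ is an inverse limit of finite pointed complexes.

Choose a non-zero $u\in\widetilde H^m(Y)$. By the above, an element of degree $2m-1$ in the image of $r$ has the form
\[
\sum_{n<m}\ \sum_{i=0}^n w^{2m-1-n-i}\Sq^i a_n,\qquad a_n\in\widetilde H^n(Y).
\]
If this is non-zero, let $n$ be the least index with $a_n\neq0$. Its component in $\widetilde H^n(Y)\otimes\F_2[w]$ is then $w^{2m-1-n}a_n\neq0$. Since $n<m$, the element cannot equal $w^{m-1}u$.

So $w^{m-1}u$ is not in the image of $r$. By exactness,
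\[
w_Z^{m-1}\smile\delta(u)=\delta(w^{m-1}u)\neq0,
\]
and hence $w_Z^{m-1}\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dimension}]
Write $\vcd_{\F_2}(\Gamma)=m+1$; we may assume $m\geq1$. Let $Z$ be the complement of a point in $\partial_\infty\Gamma$. By (B4), $H^m_c(Z)\neq0$, so $w_Z^{m-1}\neq0$ by Lemma~\ref{lem:BU}. Proposition~\ref{prop:real} gives $m-1<h(d,k)$, which is the required bound.

For sharpness, write $k=2^a(2b+1)$ with $a\leq3$, and put $n=2^a+1$. The group $\Spin(n,1)$ has a real spin or half-spin representation of dimension $2^{a+1}$. In it a hyperbolic translation has two eigenvalue moduli, each of multiplicity $2^a$. The sum of $2b+1$ copies makes any cocompact lattice of $\Spin(n,1)$ a $k$-Anosov subgroup of $\SL_{2k}(\R)$. Such a lattice has $\vcd_{\F_2}=n=h(2k,k)+1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:integral}]
Put $N:=d-k$. The congruence hypothesis excludes the exceptional pairs of \cite[Thm.~1.3]{CT}, so $\vcd(\Gamma)\leq N$. Suppose that equality holds. By (B4) and the countable sum theorem for dimension, $\partial_\infty\Gamma$ has a proper compact subset $K$ of dimension $N-1$. By Proposition~\ref{prop:real}, $K$ embeds in $\R^N$.

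A theorem of Alexandroff \cite{Ale} states that a compact subset of $\R^N$ of dimension $N-1$ separates some open ball $U$. By Alexander duality, $Z:=K\cap U$ then satisfies $H_c^{N-1}(Z)\neq0$. Lemma~\ref{lem:BU} and Proposition~\ref{prop:real} give $h(d,k)\geq N-1$.

It follows that $\binom Nj$ is even for $N-k<j<N-1$, that is, $\binom Ni$ is even for $2\leq i\leq k-1$. Take $i=2,4,\dots,2^{s-1}$. By Lucas' theorem, the corresponding binary digits of $N$ vanish. Hence $N\equiv0,1\bmod2^s$, a contradiction.
\end{proof}

\section{Questions}

For $d\not\equiv 2\bmod4$, the group $\SL_d(\C)$ has no symplectic fundamental representation, and Proposition~\ref{prop:complex} is not available.

\begin{question}
For which $d\geq4$ with $d\not\equiv2\bmod4$ does $\SL_d(\C)$ contain a Borel Anosov subgroup with non-planar boundary?
\end{question}

Theorem~\ref{thm:dimension} does not detect odd torsion. When $16\mid k$, it also leaves a gap above the examples coming from spin representations, which have dimension $\rho(k)+1$, where $\rho$ is the Radon--Hurwitz function.

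\begin{question}
Does every $k$-Anosov subgroup $\Gamma$ of $\SL_{2k}(\R)$ satisfy $\vcd(\Gamma)\leq\rho(k)+1$?
\end{question}

The answer is positive for $k$ odd by \cite{Tso}, and for $k\equiv2\bmod4$ by Theorem~\ref{thm:real}.

\end{document}
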